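\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\wh}{\widehat}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mB}{\mathbb{B}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title{A universal bound for Seifert surfaces of fixed genus in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K10; Secondary 57K30, 57K45}
\keywords{Seifert surface, Kakimizu complex, 4-ball, slice genus, thin position.}

\begin{abstract}
We prove that for each $g$ there is a constant $C(g)$ such that the genus $g$ Seifert surfaces of any knot $K\subset\mS^3$, once pushed into the 4-ball, fall into at most $C(g)$ smooth isotopy classes. If $K$ is hyperbolic the isotopies can be taken to fix $K$. For isotopy within $\mS^3$, such a bound is known for hyperbolic knots of genus one and is known to fail in every higher genus. We show that, for minimal genus surfaces, it holds again for all hyperbolic knots whose slice genus equals their genus. In each genus these knots therefore have only finitely many Kakimizu complexes.
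\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\mS^3$ be a knot, with genus $g(K)$ and smooth slice genus $g_4(K)$. The isotopy classes of minimal genus Seifert surfaces for $K$ are the vertices of the Kakimizu complex $MS(K)$ \cite{kak}, whose simplices record which surfaces can be made disjoint.

A hyperbolic knot has finitely many incompressible Seifert surfaces of each genus \cite{ss}, and one may ask whether the genus alone bounds their number. In genus one it does. Y.\ Tsutsumi \cite{tsu1} bounded the number of disjoint nonparallel Seifert tori by 7. L.\ G.\ Valdez-S\'anchez lowered this to the optimal value 5 \cite{vs1} and went on to determine $MS(K)$ \cite{vs2}, which turns out to have at most 5 vertices. For every $g\geq2$, however, there are hyperbolic knots of genus $g$ with arbitrarily many disjoint nonparallel minimal genus Seifert surfaces \cite{tsu2}. The general upper bounds therefore involve the size of the knot, as in the bound by volume of M.\ Lackenby and A.\ Tsvietkova \cite{lt}.

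There is a second natural way to compare Seifert surfaces, which is to push their interiors into $\mB^4$. C.\ Livingston \cite{liv} asked whether surfaces of equal genus then always become isotopic. K.\ Hayden, S.\ Kim, M.\ Miller, J.\ Park and I.\ Sundberg \cite{hkmps} showed that they do not, and more examples appear in \cite{feher,afmw}. S.\ Kim, M.\ Miller and J.\ Yoo proved uniqueness for nonsplit alternating links, and asked how many minimal genus Seifert surfaces a hyperbolic knot has up to isotopy rel boundary in $\mB^4$ \cite[Question 4.3]{kmy}.

We show that in the 4-ball the universal bound extends from genus one to every genus, and from hyperbolic knots to all knots.

\begin{thm}\label{main1}
For each $g\geq0$ there is a constant $C(g)$ with the following properties.
\begin{enumerate}
\item For every knot $K\subset\mS^3$, the genus $g$ Seifert surfaces for $K$, pushed into $\mB^4$, fall into at most $C(g)$ classes under smooth ambient isotopy of $\mB^4$.
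\item If $K$ is hyperbolic, they fall into at most $C(g)$ classes under smooth isotopy rel boundary.
\end{enumerate}
\end{thm}

The surfaces need not be disjoint, incompressible, or of minimal genus. If $M$ is a Seifert matrix, then $M+M^T$ is the intersection form of the double cover of $\mB^4$ branched over the pushed-in surface. So the genus $g$ Seifert surfaces of one knot realize at most $C(g)$ congruence classes of such forms; see \cite{afmw,ly} for the corresponding realization problem.

The same method gives a bound within $\mS^3$.

\begin{thm}\label{main2}
For each $g\geq1$ there is a constant $C'(g)$ such that, if $K$ is a hyperbolic knot with $g_4(K)=g(K)=g$, then $MS(K)$ has at most $C'(g)$ vertices.
\end{thm}

Thus a hyperbolic knot with very many minimal genus Seifert surfaces bounds a surface of smaller genus in $\mB^4$. Theorem~\ref{main2} applies to all hyperbolic strongly quasipositive knots \cite{rud}. Neither hypothesis can be dropped, by \cite{tsu2} and by J.\ Eisner's theorem \cite{eis} applied to a sum of two nonfibered positive knots. The special alternating knots of \cite{banks} show that $C'(g)\geq2^{2g-1}$.

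We now outline the proof. Section~\ref{prelim} contains the 4-dimensional input. Its main point is that a subsurface $F$ of a Seifert surface can be pushed deeper than the rest and then moved as if the rest were absent. In particular $F$ may be compressed along disks that the knot passes through. Special cases of this device appear in \cite{hkmps,feher}.

In Section~\ref{stacks} we introduce {\it stacks}, which are families of disjoint surfaces with parallel boundaries. Thin position and a count in a planar graph show that the members of an incompressible stack can be cut along common bands, in at most six groups. This step follows the use of Gabai's planar surfaces in \cite{tsu1,vs1}. In Section~\ref{count} we alternate cutting and compressing to bound the number of classes in any stack.

Sections~\ref{hyp} and \ref{fam} show that every sufficiently large family of incompressible Seifert surfaces of bounded genus contains many that agree outside a stack. As in \cite{lt}, least area surfaces give representatives of bounded weight in a cell structure of bounded local complexity. We then apply the sunflower lemma and Ramsey's theorem, which remove the dependence on the volume. Both theorems are proved at the end of Section~\ref{fam}.

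Some questions remain open. Our constants are enormous, and we do not know the true growth of $C(g)$ or $C'(g)$. The method also does not settle K.\ Motegi's question, which motivated \cite{tsu1,vs1}, of whether surgeries on hyperbolic knots have a bounded number of JSJ pieces. The punctured tori that arise there have unbounded Euler characteristic.

\section{Preliminaries}\label{prelim}

We work in the smooth category and round corners without comment. In dimension three we also use PL constructions. A {\it Seifert surface} for an oriented link $L$ is a compact oriented surface $F\subset\mS^3$ with $\partial F=L$ and no closed components; it may be disconnected. Its {\it complexity} is
\[
c(F)=\sum_{G}\max\{0,\,2b_1(G)-1\},
\]
where $G$ runs over the components of $F$. Cutting along an arc never increases $c$. Cutting along an essential arc, deleting an annulus component, and compressing (discarding any closed component) all decrease it.

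\subsection{Pushed-in surfaces}

Identify a collar of $\partial\mB^4$ with $\mS^3\times[0,1)$. The {\it push-in} of $F$ is the graph of a function $F\to[0,1)$ that vanishes exactly on $L$. It is well defined up to isotopy rel $L$. We write $F\approx F'$ if $\partial F=\partial F'$ and the push-ins are isotopic rel boundary.

\begin{lem}\label{replace}
Let $F$ and $P\cup F$ be Seifert surfaces, where $P\cap F$ is a union of common boundary components of $P$ and $F$. The push-in of $P\cup F$ is the union of a cobordism in $\mS^3\times[0,\frac12]$, which depends only on $P$ and $\partial F$, and a push-in of $F$ into the remaining 4-ball. In particular, if $P\cup F'$ is another such surface and $F\approx F'$, then $P\cup F\approx P\cup F'$.
\end{lem}

\begin{proof}
Place $P$ at depth $\frac14$ and $F$ at depth $\frac34$. Join them to each other and to $\mS^3$ by vertical annuli over their boundary circles. The result is isotopic rel boundary to a graph over $P\cup F$.
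\end{proof}

\subsection{Markings and compressions}

Let $G(F)$ be the free group with one generator $x_a$ for each component $a$ of $F$. Reading the signed intersections of a loop with $F$ defines a homomorphism
\[
\varphi_F:\pi_1(\mS^3\setminus L)\to G(F),
\]
which is onto because $\mS^3\setminus F$ is connected. Cutting $\mB^4$ along the trace of the push leaves a ball. Hence the complement of the push-in has fundamental group $G(F)$, the map $\varphi_F$ is induced by inclusion, and the peripheral subgroup of $a$ is $\langle x_a\rangle$.

If $F\approx F'$ then $\ker\varphi_F=\ker\varphi_{F'}$, and the components of $F$ and $F'$ correspond through their boundaries, so that $G(F)=G(F')$. We write $F\equiv F'$ if $F\approx F'$ and moreover $\varphi_F$ and $\varphi_{F'}$ differ by an inner automorphism.

We use two standard facts.
\begin{enumerate}
\item[(H1)] The result of surgery on an oriented surface in a 4-manifold along a 1-handle compatible with the orientation depends only on the homotopy class of the core arc. These classes correspond to double cosets of the peripheral subgroups \cite{boyle}, \cite[\S2]{bs}.
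\item[(H2)] A closed connected surface in $\mS^3\subset\mS^4$ is unknotted, that is, a connected sum of standard tori \cite{hk}.
\end{enumerate}

Compress $F$ along a disk in $\mS^3\setminus L$, discard the closed component $\Sigma$ if one appears, and call the result $F^-$. The {\it type} of the compression consists of
\begin{itemize}
\item the partition of the components of $L$ given by $F^-$,
\item the components of $F^-$ that contain copies of the disk, and
\item if $\Sigma$ appears, its genus and the set of components of $F^-$ on its positive side.
\end{itemize}
The number of types is bounded in terms of $c(F)$ and the number of components of $L$.

\begin{lem}\label{compress}
\begin{enumerate}
\item If $F$ and $F^-$ have the same number of components, the push-in of $F$ is the connected sum of the push-in of $F^-$ with standard tori.
\item If $F_1$ and $F_2$ have compressions of the same type and $F_1^-\equiv F_2^-$, then $F_1\equiv F_2$.
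\end{enumerate}
\end{lem}

\begin{proof}
Let $F^*$ be the compressed surface, with $\Sigma$ included. The push-in of $F$ is obtained from that of $F^*$ by surgery along a 1-handle. Its core is the arc dual to the disk, placed at constant depth. This arc misses the trace of the push, so it represents the trivial double coset.

If both ends of the arc lie on one component, (H1) shows that the surgery adds a standard torus. If $\Sigma$ appears, place it deeper than $F^-$ and let the core descend monotonically to it. The sphere at an intermediate depth then exhibits a connected sum with $\Sigma$, and (H2) applies. This proves (1), and shows that $F_1\approx F_2$ in these two cases.

In the remaining case the core joins distinct components $a,b$ of $F^-$. Such an arc represents the trivial double coset iff the meridians at its two ends, joined along it, form a pair conjugate to $(x_a,x_b)$. An isotopy rel boundary from $F_1^-$ to $F_2^-$ induces an isomorphism that carries $\varphi_{F_1^-}$ to $\varphi_{F_2^-}$, and which is therefore inner. So it preserves the trivial double coset, and $F_1\approx F_2$ by (H1).

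It remains to compare the homomorphisms. We obtain $\varphi_F$ from $\varphi_{F^*}$ by identifying the generators at the two ends of the core. If $\Sigma$ appears, take the base point on its negative side. Then $\varphi_{F^*}$ is obtained from $\varphi_{F^-}$ by substituting $x_\Sigma x_ax_\Sigma^{-1}$ for $x_a$ whenever $a$ lies on the positive side. Hence $\varphi_{F^-}$ and the type determine $\varphi_F$ up to conjugation.
\end{proof}

\begin{lem}\label{annuli}
If two annuli $A,A'\subset\mS^3$ have the same oriented boundary, and this boundary is the 2-component unlink, then $A\approx A'$.
\end{lem}

\begin{proof}
The linking number is zero, so each annulus induces the zero framing on its boundary and is therefore compressible in the link exterior. Compression gives a pair of disjoint spanning disks. Such a pair is unique up to an isotopy of $\mS^3$ fixing the link, so Lemma~\ref{compress}(2) applies.
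\end{proof}

\section{Stacks}\label{stacks}

\subsection{Definition}

Let $V\subset\mS^3$ be a union of disjoint solid tori $V_a=\mS^1\times[0,1]\times[0,1]$, with coordinates $(\theta,x,y)$, and let $E=\mS^3\setminus\intr V$. The annuli $y=1$ and $y=0$ are the {\it top} and the {\it bottom} of $V_a$.

A {\it stack} is a sequence $F_1,\dots,F_N$ of disjoint oriented surfaces without closed components, properly embedded in $E$, such that for each $a$:
\begin{itemize}
\item $F_i\cap V_a=\mS^1\times X_{a,i}\times\{1\}$, where $X_{a,i}\subset(0,1)$ has $k_a\geq1$ points;
\item $X_{a,1}<X_{a,2}<\dots<X_{a,N}$;
\item the orientation of the $j$th circle of $F_i\cap V_a$ does not depend on $i$.
\end{itemize}
We call these circles {\it strands}. The stack has {\it size} $(c,\ell)$ if $c(F_i)\leq c$ for all $i$ and $\sum_a k_a\leq\ell$. A subsequence of a stack is a stack.

Fix sets $X_a\subset(0,1)$ of $k_a$ points and let $L=\bigcup_a\mS^1\times X_a\times\{0\}$. In the $(x,y)$ square, join $X_{a,i}\times\{1\}$ to $X_a\times\{0\}$ by disjoint straight segments. The corresponding annuli in $V$ extend $F_i$ to a Seifert surface $\wh F_i$ for $L$. The link $L$ does not depend on $i$.

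\begin{lem}\label{marking}
In a stack of size $(c,\ell)$, each $\approx$ class of the surfaces $\wh F_i$ splits into a number of $\equiv$ classes that is bounded in terms of $\ell$.
\end{lem}

\begin{proof}
Fix $i$, suppose $\wh F_j\approx\wh F_i$, and write $\varphi_i,\varphi_j$ for the two homomorphisms. Apart from $L$ the two surfaces meet in at most $\ell^2$ circles, so $\wh F_j\setminus\wh F_i$ has at most $\ell+\ell^2$ components. Any two points of $\mS^3\setminus\wh F_i$ are joined by a path in this set that crosses each such component at most once. Hence for each generator $x_a$ there is a loop $m_a$ with $\varphi_i(m_a)=x_a$ such that $\varphi_j(m_a)$ has length at most $2(\ell+\ell^2)$. Since $\ker\varphi_i=\ker\varphi_j$, the words $\varphi_j(m_a)$ determine $\varphi_j$ from $\varphi_i$.
\end{proof}

\subsection{A meridional planar surface}

For knots the next lemma is \cite[Lemma 4.4]{gabai}. Links require a modification, because the usual argument may isotope a whole component into a level sphere.

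\begin{lem}\label{thin}
Let $E$ be the exterior of a link $C\subset\mS^3$. Let $F\subset E$ be an orientable incompressible surface without disk components that meets each boundary torus in a nonempty family of circles of integral slope. Then there is a planar surface $Q\subset E$ with nonempty meridional boundary, meeting $\partial F$ minimally, such that every arc of $Q\cap F$ is essential in $F$.
\end{lem}

\begin{proof}
Extend $F$ to $C$ by radial annuli, which we call sheets, and frame $C$ by them. Let $h$ be the standard height function on $\mS^3$. Consider positions of $C$ in which each component is either Morse or {\it flat}, meaning that it lies in a level sphere and has framing zero. We require critical points and flat components to lie at distinct heights. Choose such a position that minimizes the width \cite{gabai} of the sublink of Morse components.

If all components were flat, the circles $\partial F$ would bound disks in $E$, contrary to our hypotheses. So there is a minimum at a height $t_0$ such that the next critical point of the Morse sublink is a maximum, at a height $t_1$. Arrange that one sheet rises straight up from this minimum, one sheet hangs straight down from this maximum, and the sheets along flat components are transverse to the level spheres. Subject to this, put $F$ in general position with respect to $h$.

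Call a regular level {\it high} ({\it low}) if some outermost arc of its intersection with $F$ cuts off a disk of $F$ whose boundary arc on $C$ lies above (below) the level. A level in $(t_0,t_1)$ that is neither high nor low gives the required $Q$. Suppose there is none.

Levels near $t_0$ are low and levels near $t_1$ are high. Passing a center of $h|F$ or a flat component does not change the arcs of intersection. So either some level is both high and low, or the levels are low just below some saddle and high just above it. Let $F'$ be a nearby parallel copy of $F$, with its own sheets. In the second case choose the side on which $F'$ lies so that its saddle is the higher one. In either case there is a level $t$ that is high for $F$ and low for $F'$.

The corresponding disks $D^+\subset F$ and $D^-\subset F'$ meet at most in corners on $C$. Use them to isotope two arcs $\beta^\pm\subset C$ onto arcs $\alpha^\pm\subset h^{-1}(t)$. If $\beta^+$ and $\beta^-$ share at most one endpoint, the usual move of \cite{gabai} now reduces the width, a contradiction.

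Otherwise $C_0=\beta^+\cup\beta^-$ is a component of $C$, and it has been moved onto the level circle $\alpha=\alpha^+\cup\alpha^-$. Let $C_0'$ be a framing push-off of $C_0$ lying just to one side of the sheet of $D^+$. It misses $D^\pm$, so $\operatorname{lk}(C_0',C_0)=\operatorname{lk}(C_0',\alpha)$. It meets the level sphere in two points, which lie next to the two ends of $\alpha^+$ and on the same side of $D^+$. These points are on the same side of $\alpha$, so the linking number is zero. Thus $C_0$ has become flat, and the width has again decreased.
\end{proof}

\subsection{Rectangles}

Let $I$ be an interval of at least three indices in a stack, and let $F=\bigcup_i F_i$. A {\it rectangle for $I$} is a square $R=[0,1]\times[0,1]$ embedded in $E$ such that
\begin{itemize}
\item $R\cap F$ consists of arcs $[0,1]\times\{s\}$ that are essential in $F$;
\item $R\cap\partial E$ consists of the left and right sides of $R$, which are arcs $\theta=\text{const}$ on the tops of solid tori $V_a$ and $V_b$;
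\item each of these sides crosses exactly the strands of the $F_i$ with $i\in I$, in increasing order.
\end{itemize}
Then $k_a=k_b$. We allow $a=b$, in which case each arc of $R\cap F$ has both ends on the same strand.

\begin{lem}\label{rect}
Suppose that $E$ is irreducible and that $F$ is incompressible and boundary incompressible, with no disk components. After at most five indices are omitted, the rest split into at most six intervals, each of which has a rectangle or has at most two elements.
\end{lem}

\begin{proof}
Take $Q$ from Lemma~\ref{thin} and remove the circles of $Q\cap F$ that bound disks in $Q$. View the arcs of $Q\cap F$ as the edges of a planar graph whose vertices are the components of $\partial Q$. Choose an innermost component $\Gamma$ of this graph, so that the other components and all circles of $Q\cap F$ lie in a single face of $\Gamma$. None of the other faces is a monogon, since $F$ is boundary incompressible. Collapse those that are bigons.

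The resulting graph has $v$ vertices, $e$ edges and $f$ faces, and all faces but one have at least three sides. Thus $2e\geq3(f-1)+1$, and $v-e+f=2$ gives $e\leq3v-4$. So some vertex has valence at most five. It is a meridian of some $V_a$, and the strands on $V_a$ split cyclically into at most five runs, each lying at one end of a family of parallel edges.

Omit every index $i$ for which a break between runs separates two strands of $F_i$. Cutting also between $F_N$ and $F_1$, we get at most six intervals $I$ whose strands lie in a single run. The bigons between these strands, slightly enlarged, form a square $R$ with the required left side.

Suppose $|I|\geq3$. The right side of $R$ crosses consecutive strands on some $V_b$, with the same sequence of indices as the left side: each $i\in I$ occurs $k_a$ times, in increasing order. This forces $k_b=k_a$, and forces the right side to run along the top of $V_b$ in the increasing direction.
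\end{proof}

\begin{lem}\label{cut}
Suppose that a stack of size $(c,\ell)$ has a rectangle $R$ for $I$. Then there are a surface $P_0$ and a stack $(F_i')_{i\in I}$ of size $(c-1,2\ell)$ such that $\wh F_i$ is isotopic rel $L$ to $P_0\cup\wh F_i'$ for all $i\in I$. The surface $F_i'$ is $F_i$ cut along $R$. The isotopies take place in $V$ together with a neighborhood of $R$ and of the tops.
\end{lem}

\begin{proof}
Forget the surfaces with index outside $I$, and stretch the tops so that the sides of $R$ run across their full width. The union $W$ of $V_a\cup V_b$ with a neighborhood of their tops and of $R$ is a product $\Pi\times[0,1]$ whose last coordinate extends $x$. Here $\Pi$ is a pair of pants, made from one or two annuli and a band. Call a boundary circle of $\Pi$ {\it old} if it corresponds to a bottom, and {\it new} otherwise.

The surface $\wh F_i\cap W$ is the union of the graphs of $k_a$ functions $u_1<\dots<u_{k_a}$ on $\Pi$. These are constant on each boundary circle, and their values on the old circles do not depend on $i$. By linear interpolation, any two such systems with the same boundary values are isotopic rel boundary. So we may take the functions to be independent of $i$ outside a collar $Z$ of the new circles, and linear across $Z$.

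Let $P_0$ be the union of the graphs over $\Pi\setminus Z$, and replace $V_a\cup V_b$ by $Z\times[0,1]$. This gives the new stack. It has at most $\ell+k_a$ strands per surface, and each $F_i$ has been cut along at least one essential arc.
\end{proof}

\section{Counting the surfaces in a stack}\label{count}

In this section {\it bounded} means bounded in terms of $c$ and $\ell$. When counting classes we may split a stack into a bounded number of substacks, and omit a bounded number of its members.

\subsection{Isotopy in $\mB^4$}

\begin{prop}\label{stack4}
There is a number $D(c,\ell)$ such that, in every stack of size $(c,\ell)$, the surfaces $\wh F_i$ fall into at most $D(c,\ell)$ classes under $\approx$.
\end{prop}

\begin{proof}
We use induction on $c$, for all $\ell$ at once. Let $F=\bigcup_iF_i$.

\medskip
(I) {\it We may assume that $F$ is incompressible in $E$.}

Compress $F$ repeatedly, discarding closed components. Each step changes a single $F_i$, and each $F_i$ changes at most $c$ times. The result is an incompressible stack $(F_i^\circ)$ of the same size. If its surfaces fall into a bounded number of $\approx$ classes, then by Lemma~\ref{marking} they fall into a bounded number of $\equiv$ classes. By Lemma~\ref{compress}(2), the $\equiv$ class of $\wh F_i$ is determined by that of $\wh F_i^\circ$ and by the sequence of types of its compressions. The number of such sequences is bounded.

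\medskip
(II) {\it The case in which all components of $F$ are disks.} This includes the case $c=0$.

For each $a$, the disks with boundary on $V_a$ cut the solid torus $\mS^3\setminus\intr V_a$ into balls. Every other $V_b$ lies, together with its disks, in one of these balls. Hence fewer than $\ell$ of the balls contain anything, and the others are parallelisms between consecutive disks.

It follows that, for all but a bounded number of $i$, the disks of $F_i\cup F_{i+1}$ on each $V_a$ are mutually parallel, through disjoint product regions. Sliding across these regions is an isotopy rel $L$ from $\wh F_i$ to $\wh F_{i+1}$.

\medskip
(III) {\it Splitting spheres and boundary parallel annuli.}

Suppose now that some strand, on $V_{a_0}$ say, does not bound a disk of $F$. By incompressibility no strand on $V_{a_0}$ does. A reducible manifold has a reducing sphere disjoint from any given incompressible surface. So there are fewer than $\ell$ disjoint balls $B_j\subset\mS^3\setminus V_{a_0}$, with boundaries disjoint from $F\cup V$, such that the solid tori outside the balls have irreducible exterior $E_0$. The parts $F_i^0$ of the $F_i$ outside the balls form an incompressible stack in $E_0$. This stack has no disk components, for otherwise $E_0$ would be a solid torus and the disk would have its boundary on $V_{a_0}$.

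Call an annulus component of $F_i^0$ {\it short} if it is parallel in $E_0$ into the top of some $V_a$. The region of parallelism meets no $F_j^0$ with $j\neq i$, so the regions belonging to different indices are disjoint. Omit the indices for which such a region contains one of the balls.

If $F_i^0$ still has a short annulus, an innermost one joins two adjacent strands. Split these indices into substacks according to the positions of the two strands. Within one substack, $\wh F_i$ is isotopic rel $L$ to $A\sqcup\wh F_i'$, where $A$ is a fixed annulus in a bottom and $F_i'$ is $F_i$ with the short annulus deleted. The $F_i'$ form a stack of size $(c-1,\ell)$, after we drop any solid torus left without strands. Induction and Lemma~\ref{replace} take care of these substacks.

Consider the substack of indices with no short annulus, and assume it has at least two members. Then it has no boundary parallel annulus at all. Indeed, such an annulus in $F_i^0$, not being short, would cut off a solid torus containing all the strands of $F_j^0$ on some $V_a$, for each $j\neq i$. The components of $F_j^0$ in that solid torus would be short annuli. Since $E_0$ is irreducible with toral boundary, this substack is therefore boundary incompressible in $E_0$.

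\medskip
(IV) {\it Cutting.}

Apply Lemma~\ref{rect} to this last substack in $E_0$, and move the rectangles off the balls $B_j$. For each rectangle, Lemma~\ref{cut} writes the corresponding surfaces as $P_0\cup\wh F_i'$ for a stack of size $(c-1,2\ell)$. Induction and Lemma~\ref{replace} complete the proof.
\end{proof}

\subsection{Isotopy in $\mS^3$}

We say that a surface $P$ {\it completes} a stack if $P$ is disjoint from every $F_i$, meets $V$ only in the bottoms, and each $S_i=P\cup\wh F_i$ is a Seifert surface for a fixed knot $K\subset\partial P$.

\begin{prop}\label{stack3}
There is a number $D'(c,\ell)$ with the following property. Suppose that $P$ completes a stack of size $(c,\ell)$, that each $S_i$ has genus $g_4(K)$, and that the components of $\wh F_i$ are $\pi_1$-injective in $S_i$. Then the $S_i$ fall into at most $D'(c,\ell)$ classes under isotopy in $\mS^3$ rel $K$.
\end{prop}

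\begin{proof}
We follow the previous induction, adding $A$ or $P_0$ to $P$ at each step. The hypotheses pass to the new stacks. We must check that step (I) is never needed, and that the isotopies in the other steps miss $P$.

Suppose that some $F_i$ compresses in $E$. The compressing curve is essential in $S_i$. Cap the cobordism of Lemma~\ref{replace} with a push-in of the compressed surface. This gives a surface in $\mB^4$ whose component containing $K$ has genus less than $g_4(K)$, which is impossible. So $F$ is incompressible.

Since $S_i$ is connected, each component of $P$ meets a bottom. So $P$ lies in those components of $E\setminus F$, at most $\ell$ in number, that contain a bottom. The product regions used in (II) and (III) contain no bottom, and hence miss $P$.

Before step (IV), split the stack so that all the $\wh F_i$ induce the same partition of $L$. Let $R$ be a rectangle for $I$ with left side on $V_a$. For $i\in I$ let $G_i$ be the component of $F_i$ that contains its first strand on $V_a$. The $G_i$ have the same intersection numbers with all meridians, so they are homologous in $(E,\partial E)$.

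We claim that $G_i$ is nonseparating. If not, its strands on each solid torus cancel algebraically. It is not a disk, since it contains an essential arc of $R\cap F$. It is not an annulus, since that arc would then join two different strands of $V_a$. So $\chi(G_i)<0$. The corresponding sublink of $L$ bounds disjoint oriented annuli in $V$. Using Lemma~\ref{replace}, substitute these annuli for the component of $\wh F_i$ containing $G_i$. The resulting surface in $\mB^4$ has larger Euler characteristic than $S_i$. It has no sphere components, because the curves $\partial G_i$ are essential in $S_i$. So $K$ bounds a surface of genus less than $g_4(K)$, a contradiction.

Disjoint, connected, homologous, nonseparating surfaces cut $E$ into cyclically arranged regions, each adjacent to two of the surfaces. Omit from $I$ the at most $2\ell$ indices for which $G_i$ is adjacent to a region that meets $P$. A bounded number of intervals remain, and over each of them the corresponding part of $R$ misses $P$. Lemma~\ref{cut} now applies in the complement of $P$.
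\end{proof}

\section{Essential surfaces in hyperbolic manifolds}\label{hyp}

The next lemma is a weak form of an estimate in \cite{lt}. We include a proof from published results.

\begin{lem}\label{spine}
There are a constant $d$ and a function $w(n)$ such that every compact orientable 3-manifold $W$ whose interior is cusped hyperbolic of finite volume contains a compact 2-complex $Y\subset\intr W$ with the following properties.
\begin{enumerate}
\item $Y$ is a union of closed 2-cells. Each of them has at most $d$ edges and meets at most $d$ other 2-cells.
\item $Y$ cuts $W$ into balls, $\pi_1$-injective solid tori (called tubes), and a collar of each boundary torus.
\item Let $G\subset W$ be an orientable essential surface without closed components and with $\chi(G)\geq-n$. After an isotopy, $G$ meets the edges of $Y$ in at most $w(n)$ points, meets the 2-cells in arcs, and meets each piece in (2) in disks and incompressible annuli.
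\end{enumerate}
\end{lem}

\begin{proof}
Fix a Margulis constant. Take the cusps of the thin part and the Margulis tubes of radius at least 3, shrink each by distance 1, and call their union $\mathcal T$. A Margulis tube of radius less than 3 has core length bounded below \cite{mey}. So there is a universal $\mu>0$ such that the 1-neighborhood of $W\setminus\mathcal T$ lies in the $\mu$-thick part.

W.\ Breslin \cite{bre} constructs a geodesic triangulation with small simplices whose tetrahedra in the $\mu$-thick part belong to a compact family of nondegenerate shapes, depending only on $\mu$. After a fixed edgewise subdivision these tetrahedra are as small as we please, and their shapes remain uniformly nondegenerate. The simplexwise linear interpolation of the signed distance to $\partial\mathcal T$ is then strictly monotone along normal geodesics near $\partial\mathcal T$, so its zero set is isotopic to $\partial\mathcal T$. Hence the dual 3-cells of the vertices in $\mathcal T$ form a submanifold isotopic to $\mathcal T$. Let $Y$ be the union of the dual 2-cells of the edges that have an endpoint outside $\mathcal T$. Then (1) and (2) hold.

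By \cite{fhs} and its extension to cusped manifolds \cite[\S3]{rub}, each component of $G$ is isotopic to a least area surface, or to the boundary of a thin neighborhood of a one-sided least area surface. These surfaces are pairwise disjoint or equal, since otherwise an exchange across a product region would reduce area. Each has area at most $2\pi|\chi|$. So we may assume that $G$ is embedded with area at most $2\pi n+1$.

The edges of $Y$ are unions of segments from a center $b_\tau$ of a tetrahedron $\tau$ to a center $b_\sigma$ of one of its faces $\sigma$. Different choices of centers give ambient isotopic complexes. Choose $b_\tau$ uniformly at random in a half-size concentric copy of $\tau$, and $b_\sigma$ uniformly in $\sigma$. A random point of the random segment $[b_\tau,b_\sigma]$ has universally bounded density in $\tau$. By the coarea formula, the expected number of points of $G$ on this segment is at most a universal multiple of the area of $G\cap\tau$. Summing over $\tau$ gives the bound $w(n)$ for some choice of centers, and hence for the fixed $Y$ after an isotopy of $G$.

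Now minimize the number of points of $G$ on the edges, and then the number of circles of $G$ in the 2-cells. As $G$ is incompressible and $W$ is irreducible, no such circles remain. If a component of $G$ in one of the pieces had a compressing disk there, its boundary would bound a disk in $G$ that meets the edges of $Y$. Exchanging the two disks would reduce the number of points. So all these components are incompressible, and therefore they are disks or annuli.
\end{proof}

\section{Large families of Seifert surfaces}\label{fam}

Call two Seifert surfaces for $K$ {\it equivalent} if they are related by a sequence of $\approx$ relations and orientation preserving diffeomorphisms of $\mS^3$ that fix $K$ pointwise. Such diffeomorphisms are isotopic to the identity \cite{cerf}, so equivalent surfaces have ambient isotopic push-ins. Below we allow the empty stack, for which $V$ and all the $F_i$ are empty.

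\begin{prop}\label{sunflower}
For each $g$ there are $c,\ell$, and for each $N$ there is an $N'$, such that the following holds. Among any $N'$ incompressible Seifert surfaces of genus at most $g$ for a knot $K$ there are $N$, say $S_1,\dots,S_N$, that are equivalent to surfaces $P\cup\wh F_i$, where $(F_i)$ is a stack of size $(c,\ell)$ and $P$ completes it.

If $K$ is hyperbolic, then $S_i$ is isotopic to $P\cup\wh F_i$ in $\mS^3$ rel $K$, and the components of $\wh F_i$ are $\pi_1$-injective in this surface.
\end{prop}

\begin{proof}
We may assume that $K$ is nontrivial. Here {\it bounded} means bounded in terms of $g$. We pass to a subfamily a bounded number of times. Each time, the subfamily can be made as large as we wish by starting with a large enough family, independently of $K$.

The Seifert fibered JSJ pieces of the exterior of $K$ are torus knot exteriors, cable spaces and composing spaces \cite[Lemma VI.3.4]{js}. Their bases are planar orbifolds of Euler characteristic at most $-\frac16$. In each hyperbolic piece fix a complex $Y$ as in Lemma~\ref{spine}.

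\medskip
(I) {\it Normal position.}

Isotope each surface $S$ to meet the JSJ tori minimally. It then meets each piece in an essential surface, which we take to be horizontal or vertical in a Seifert piece. The only annuli among these parts are vertical, and the fibers on the two sides of a JSJ torus have different slopes. So each circle of $S$ on a JSJ torus bounds a part of negative Euler characteristic, and the number of these circles is bounded. In the hyperbolic pieces put $S$ in the position of Lemma~\ref{spine}(3).

The {\it support} of $S$ is the union of the closed 2-cells of the complexes $Y$ that it meets. An {\it island} of $S$ is a component of the support together with the graph that $S$ cuts out on it, up to isotopy preserving the cells. By Lemma~\ref{spine}, $S$ has a bounded number of islands, and only a bounded number of possible islands have support meeting that of a given one.

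\medskip
(II) {\it The sunflower.}

Assign to $S$ the set that consists of its islands, the tubes and collars in which it has an annulus, and the JSJ tori and Seifert pieces that it meets. These sets have bounded size. By the sunflower lemma \cite{er} we may assume that each of their elements is either {\it common}, belonging to all the surfaces, or {\it private}, belonging to just one. The private islands of one surface meet those of a bounded number of others. So we may also assume that all distinct islands have disjoint supports.

Isotope the surfaces to agree along the common islands. On the boundary of each ball, tube or collar $U$, the curves of all the surfaces are now pairwise disjoint or equal. Such a curve bounds a disk of its surface in $U$ iff it is contractible in $U$. We make these disks pairwise disjoint or equal. If some surface has an annulus in $U$, then all the essential curves on $\partial U$ have the slope of that annulus, and so all the disks in $U$ are boundary parallel. In this case we shrink $U$ slightly, so that it meets the surfaces only in annuli.

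We may assume that in each common Seifert piece the surfaces are all horizontal or all vertical. After omitting a bounded number of surfaces, no private JSJ torus lies on the boundary of a common collar or a common Seifert piece, unless that piece is a composing space in which the surfaces are vertical.

\medskip
(III) {\it Common tori and horizontal parts.}

Consider a common JSJ torus. If it bounds a hyperbolic piece, or a piece in which the surfaces are vertical, then all the surfaces have the same slope on it. Otherwise they are horizontal on both sides. A horizontal part covers its base with degree at most $12g$. So the slope is at distance at most $12g$ from two distinct fiber slopes, which leaves a bounded number of choices. We may therefore assume that the surfaces have the same slope and the same number of circles on each common torus.

A horizontal part is a union of parallel fibers of a fibration over the circle. Its boundary determines its homology class when the fibers are oriented coherently, and hence determines its isotopy class. Give each common horizontal piece boundary collars, which we count among the common collars, and make the surfaces agree in the rest of the piece. By isotopies near the tori, make them agree also on the common JSJ tori and in a neighborhood $N(K)$ bounded by the outermost torus.

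\medskip
(IV) {\it Common tubes and collars.}

Let $U$ be a common tube or collar. Fiber it by circles parallel to the boundaries of the annuli. The base $B$ is an annulus, or a disk with at most one cone point. After an isotopy rel $\partial U$, each $S_i\cap U$ is the preimage of a system of arcs in $B$. The endpoints of these arcs depend on $i$ only on a boundary circle of $B$ that faces $Y$.

List the endpoints on such a circle in order from a base point, as $z_{i,1}<\dots<z_{i,m}$. By Ramsey's theorem we may assume that $m$ is constant, and that the relative order of the points $z_{i,p}$ and $z_{j,q}$ is the same for all pairs $i<j$. Each sequence $(z_{i,p})_i$ is then constant or strictly monotone. For each $p$, either all the $z_{i,p}$ precede all the $z_{j,p+1}$, or the two sequences are monotone in the same direction and interlace.

Group together consecutive labels $p$ whose sequences interlace. The nonconstant groups occupy disjoint intervals of the circle, which contain no common endpoint. Within one such interval the endpoints of $S_1,S_2,\dots$ occur one surface after another, in one direction or the other. For instance, in the increasing case $z_{1,p+2}<z_{2,p+1}<z_{3,p}$, and hence $z_{i,p+2}<z_{j,p}$ for all $i<j$; longer groups are treated in the same way.

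For each of these intervals take a thin rectangle in $B$ with the interval as its top, and let $V_a$ be its preimage. Isotope the arcs to run straight down each rectangle to a fixed set of points on its bottom, and to avoid the rectangles otherwise. Outside the rectangles the arc systems now have the same endpoints. There is a bounded number of such systems, up to isotopy and, when $B$ is an annulus, Dehn twists. So we may assume that they coincide.

A Dehn twist of $B$ lifts to a diffeomorphism of $\mS^3$ supported in $U$. If $K$ is hyperbolic, the only collar is that of $\partial N(K)$. There we choose the lift to twist in the meridional direction, and a rotation of $N(K)$ about $K$ isotopes it to the identity.

\medskip
(V) {\it Common vertical pieces.}

Here again the surfaces are preimages of arc systems in the base $B$. In a cable space or a torus knot exterior the systems have the same endpoints. There is a bounded number of them up to diffeomorphisms of $B$ supported away from the boundary and the cone points, and these diffeomorphisms lift. So we may assume that the systems coincide.

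In a composing space, $B$ may have any number of boundary circles. The torus on the side of $K$ is common, and it bounds a solid torus in $\mS^3$ containing $K$. The meridian of this solid torus is the fiber, since any other filling would leave the remaining boundary tori incompressible on both sides in $\mS^3$. Any two fibers therefore bound disjoint disks in $\mS^3$. By Lemmas~\ref{annuli} and \ref{replace}, moving an arc across a hole of $B$ that $S_i$ does not meet preserves the $\approx$ class of $S_i$. So, up to equivalence, only the arc system in the surface $B_i$ matters, where $B_i$ is $B$ with those holes filled in. It matters only up to diffeomorphisms of $B_i$ that fix the boundary.

We may assume that each $S_i$ has private holes $h_{i,1},\dots,h_{i,s}$, and that the number of endpoints on $h_{i,a}$ does not depend on $i$. Choose disjoint subsurfaces $D_1,\dots,D_s\subset B$, where $D_a$ is a disk whose holes are the $h_{i,a}$ for all $i$. In $D_a$ take a rectangle with its bottom on the outer boundary, and let $V_a$ be its preimage. Join consecutive intervals of its top to $h_{1,a},h_{2,a},\dots$ by disjoint bands. For each $i$, draw arcs from the endpoints on $h_{i,a}$ along the band and straight down the rectangle to a fixed set of points.

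In $B_i$ the subsurface $D_a$ becomes a collar of $h_{i,a}$, which these arcs cross. So, up to a diffeomorphism of $B_i$, the arc system of $S_i$ consists of these arcs together with a system in $B\setminus\bigcup_aD_a$. The latter can be taken from a bounded list that does not depend on $i$. We may assume that it is the same for all $i$.

\medskip
(VI) {\it Conclusion.}

Let $V$ be the union of the solid tori $V_a$ chosen in (IV) and (V). Outside $V$, each surface is now the union of a part $P$ that does not depend on $i$ and a private part $F_i$. The part $F_i$ consists of the private islands with their disks, the parts in private tubes, collars and Seifert pieces, and the annuli over the bands. The $F_i$ are disjoint from $P$ and from each other.

The number of strands of $F_i$ is at most a bounded number $\ell$. Since $F_i$ has genus at most $g$, its complexity is at most $c=2(2g+\ell)$. Finally, $P$ has a bounded number of components, so we may assume that all the surfaces orient it in the same way. Then $(F_i)$ is a stack and $P$ completes it.

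If $K$ is hyperbolic, there are no JSJ tori or Seifert pieces, and every change we made was an isotopy rel $K$. The strands are essential curves in $\pi_1$-injective tubes and collars. They are therefore essential in $S_i$, and so the components of $\wh F_i$ are $\pi_1$-injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $c,\ell$ from Proposition~\ref{sunflower}, and let $N'$ correspond to $N=D(c,\ell)+1$. Among any $N'$ incompressible Seifert surfaces for $K$ of genus at most $g$, there are $N$ that are equivalent to surfaces $P\cup\wh F_i$. By Proposition~\ref{stack4} there are $i\neq j$ with $\wh F_i\approx\wh F_j$, and then $P\cup\wh F_i\approx P\cup\wh F_j$ by Lemma~\ref{replace}. So the push-ins of these incompressible surfaces fall into fewer than $N'$ ambient isotopy classes. If $K$ is hyperbolic, the same holds for isotopy rel boundary.

By Lemma~\ref{compress}(1), the push-in of any genus $g$ Seifert surface is the connected sum of the push-in of an incompressible one with the number of standard tori needed to reach genus $g$. So we may take $C(g)=N'$.
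\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Minimal genus Seifert surfaces are incompressible. Let $N'$ correspond to $N=D'(c,\ell)+1$ in Proposition~\ref{sunflower}. Among any $N'$ minimal genus Seifert surfaces for $K$, there are $N$ that satisfy the hypotheses of Proposition~\ref{stack3} after isotopies rel $K$. Two of these represent the same vertex of $MS(K)$. So we may take $C'(g)=N'$.
\end{proof}

\end{document}
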